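\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introdefinition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{introremark}{Remark}
\newtheorem*{introquestion}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
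\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\Hirz}{\mathbf{F}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\Prog}{Prog}

\title{Random groups do not act \\ birationally on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a random group in Gromov's density model, at an arbitrary positive density. We show that with probability tending to $1$, for every field $\K$, every homomorphism from $\Gamma$ to the plane Cremona group $\Cr_2(\K)$ has image of order at most $2$.

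Over $\C$ and at density $>1/3$, finiteness of the image follows from known results through property (T). Our theorem also covers the low densities, where $\Gamma$ is linear, cubulated and has the Haagerup property. We deduce that $\Gamma$ has no infinite birational action on a complex projective surface, unless the surface is ruled or elliptic over a curve of genus at least $2$. This exception does occur at density $<1/6$.

The main step is to bound the degrees of the generators up to conjugacy. For this we prove that all actions of $\Gamma$ on hyperbolic spaces, whatever their dimension, have uniformly bounded displacement, and we compare displacement with degree in the Picard--Manin space.
\end{abstract}

\renewcommand{\contentsname}{Plan of the paper}
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The subject of this paper is the set of homomorphisms from a finitely presented group $\Gamma$ to the Cremona group $\Cr_2(\K)=\Bir(\Proj^2_\K)$ of a field $\K$. Since birational maps have unbounded degree, this set has no reason to be parametrized by an algebraic variety. We address two questions:
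\begin{enumerate}[noitemsep]
\item When can one bound the degrees of the generators, after a conjugacy?
\item Does a typical group $\Gamma$ have any interesting homomorphism to $\Cr_2(\K)$?
\end{enumerate}
Our answer to the first question leads to a complete answer to the second.

\subsection*{Birational actions of random groups}
\addcontentsline{toc}{subsection}{Birational actions of random groups}

Fix $r\ge 2$. Let $F$ be the free group of rank $r$, let $S$ be the set of its $2r$ \emph{letters} (the generators and their inverses), and put $q=2r-1$. Denote by $\Omega_\ell$ the set of reduced words of length $\ell$, or else the set of cyclically reduced ones: our proofs apply to both conventions.

\begin{introdefinition}[density model, \cite{Gro93, Oll05}]
Let $d\in(0,1)$. The \emph{random group} at density $d$ and length $\ell$ is the quotient $\Gamma$ of $F$ by $\lceil q^{d\ell}\rceil$ relators drawn uniformly and independently from $\Omega_\ell$. A property holds \emph{asymptotically almost surely} (a.a.s.) when its probability tends to $1$ as $\ell\to\infty$.
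\end{introdefinition}

Let $F^+\subset F$ be the subgroup of words of even length, and let $\Gamma^+$ be its image in $\Gamma$. The index of $\Gamma^+$ is $2$ when $\ell$ is even and $1$ when $\ell$ is odd.

Gromov \cite{Gro00} predicted that random groups should not act on compact manifolds, see \cite{FS08} for a discussion and partial results. The linear counterpart of this prediction is a theorem of Kozma and Lubotzky \cite{KL19}: in a fixed dimension, the linear representations of a random group have image of order at most $2$. We settle its counterpart for birational maps of the plane.

\begin{introtheorem}[no birational action on the plane]
\label{thm:main}
Let $r\ge 2$ and $d\in(0,1)$. A.a.s., for every field $\K$, every homomorphism $\Gamma\to\Cr_2(\K)$ is trivial on $\Gamma^+$. Hence its image has order at most $2$, and is trivial when $\ell$ is odd.
\end{introtheorem}

\begin{introremark}[the role of the density]
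For $d>1/3$, random groups have property (T) \cite{Zuk03, KK13}. Cantat \cite{Can11} proved that an infinite Kazhdan subgroup of $\Cr_2(\C)$ is conjugate into $\PGL_3(\C)$. Together with \cite{KL19}, this shows that the image is finite when $d>1/3$ and $\K=\C$. Cantat and Cornulier \cite{CC19} obtained rigidity results under a weaker hypothesis, the fixed point property on $\operatorname{CAT}(0)$ cube complexes.

Both hypotheses fail for $d<1/4$ \cite{Ash22}. For $d<1/6$, the group $\Gamma$ even acts freely and cocompactly on a $\operatorname{CAT}(0)$ cube complex \cite{OW11}, and it is linear \cite{Ago13}. In particular, Theorem~\ref{thm:main} provides torsion-free cubulated hyperbolic groups, linear over $\Z$, with no non-trivial homomorphism to any plane Cremona group.
\end{introremark}

For other surfaces there is one exceptional family, and it cannot be removed.

\begin{introcorollary}[all complex projective surfaces]
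\label{cor:surfaces}
Let $r\ge2$ and $d\in(0,1)$. A.a.s., if $X$ is a complex projective surface and $\Gamma\to\Bir(X)$ has infinite image, then $X$ is birational to a ruled or elliptic surface over a curve of genus at least $2$.

Conversely if $d<1/6$, then a.a.s.\ there is a ruled surface $X$ with such a homomorphism.
\end{introcorollary}

\subsection*{From hyperbolic geometry to bounded families}
\addcontentsline{toc}{subsection}{From hyperbolic geometry to bounded families}

For a finite set $\Sigma$ of isometries of a metric space $(X,\dist)$, we define the \emph{displacement} at $o\in X$ and the \emph{minimal displacement} by
\[
\Delta_o(\Sigma)=\max\{\dist(o,so)\colon s\in \Sigma\},
\qquad
\Delta(\Sigma)=\inf\{\Delta_o(\Sigma)\colon o\in X\}.
\]
Theorem~\ref{thm:main} rests on three independent statements, proved in Sections~\ref{sec:hyperbolic}, \ref{sec:cremona} and~\ref{sec:bounded}.

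\begin{introtheorem}[bounded displacement]
\label{thm:displacement}
For $r\ge2$ and $d\in(0,1)$ there is a constant $C$ such that a.a.s., for all $\delta>0$, every isometric action $\rho$ of $\Gamma$ on a geodesic $\delta$-hyperbolic space satisfies $\Delta(\rho(S))\le C\delta$.
\end{introtheorem}

The Cremona group acts on a real hyperbolic space of infinite dimension, recalled in Subsection~\ref{subsec:picard-manin}. We denote by $\EE$ the convex hull of the orbit of the class of a line.

\begin{introtheorem}[displacement controls degree]
\label{thm:degree}
Let $\K$ be algebraically closed. Let $\Sigma\subset\Cr_2(\K)$ be a finite set generating a group $G$, whose minimal displacement on $\EE$ satisfies $\Delta(\Sigma)<\Delta$. Then at least one of the following holds:
\begin{enumerate}[noitemsep]
\item $G$ is conjugate into the Jonqui\`eres group $\PGL_2(\K(x))\rtimes\PGL_2(\K)$;
\item $G$ is conjugate into $\Aut(Y)$, where $Y$ is a blow-up of a Hirzebruch surface at $8$ points, possibly infinitely near;
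\item there is $\varphi\in\Cr_2(\K)$ such that $\deg(\varphi^{-1}s\varphi)\le 1800\,e^{2\Delta}$ for all $s\in\Sigma$.
\end{enumerate}
\end{introtheorem}

\begin{introtheorem}[no action of bounded degree]
\label{thm:bounded}
Fix $r\ge2$, $d\in(0,1)$ and integers $m,D\ge1$. A.a.s., for every field $\K$, every homomorphism $\rho\colon\Gamma\to\Bir(\Proj^m_\K)$ with $\deg\rho(s)\le D$ for all $s\in S$ is trivial on $\Gamma^+$.
\end{introtheorem}

\begin{proof}[Ideas in the proof of Theorem~\ref{thm:main}]
After rescaling, an action of $F$ with large displacement is close to an action on a real tree. For each such tree we find a language of almost full growth whose words all move a base point, for a reason that persists under perturbation. By compactness finitely many languages suffice, and each of them contains a random relator. This bounds the displacement.

A point of $\EE$ which is moved by a bounded amount either lies deep in a cusp, which must then be invariant, or lies near the class of a homaloidal net, and this bounds the degrees. Maps of bounded degree satisfy only exponentially many sets of relations of length $\ell$, so a union bound excludes them. The stabilizers of cusps are built from linear groups of bounded dimension, and the same union bound applies to those.
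\end{proof}

\subsection*{Relations to earlier work and remaining questions}
\addcontentsline{toc}{subsection}{Relations to earlier work and remaining questions}

\begin{introremark}[origin of the methods]
Theorem~\ref{thm:displacement} is a uniform version of the theorem of Dahmani, Guirardel and Przytycki \cite{DGP11} that random groups do not split. The idea of meeting finitely many languages of large growth with random relators is theirs. The rescaling argument goes back to Bestvina \cite{Bes88} and Paulin \cite{Pau88}. We use it with ultralimits and with no bound on the dimension, as Duchesne and Simon \cite{DS26} do for actions on all real hyperbolic spaces.

For a single loxodromic map, Blanc and Cantat \cite{BC16} bounded the minimal degree of a conjugate in terms of the dynamical degree. Theorem~\ref{thm:degree} is a statement of this kind for finite sets. Its proof is a quantitative form of the classical Noether--Castelnuovo reduction, and the two kinds of cusps which appear in it are those of Lonjou's Vorono\"i tessellation \cite{Lon19}.

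For linear representations, Theorem~\ref{thm:bounded} is the theorem of Kozma and Lubotzky \cite{KL19}. We count kernels with the zero-pattern method of R\'onyai, Babai and Ganapathy \cite{RBG01}, adapted so as to treat all characteristics at once.
\end{introremark}

\begin{introquestion}[higher dimension, fewer relators]
Our results do not address Gromov's prediction for smooth actions. Does Theorem~\ref{thm:main} hold for $\Bir(\Proj^m)$ when $m\ge3$? Does it hold with polynomially many relators? The proof of Theorem~\ref{thm:bounded} needs only a number of relators linear in $\ell$, whereas that of Theorem~\ref{thm:displacement} uses exponentially many and gives no explicit value for $C$.
\end{introquestion}

\subsection*{Conventions and notations}

The Gromov product is $(x\mid y)_o=\tfrac12(\dist(o,x)+\dist(o,y)-\dist(x,y))$. A metric space is \emph{$\delta$-hyperbolic} when $(x\mid z)_o\ge\min\{(x\mid y)_o,(y\mid z)_o\}-\delta$ for all $o,x,y,z$. We never assume that it is proper or complete. A \emph{real tree} is a geodesic $0$-hyperbolic space. We write $wo$ for $\rho(w)o$ when the action $\rho$ is understood.

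\section{Actions of random groups on hyperbolic spaces}
\label{sec:hyperbolic}

In this section we prove Theorem~\ref{thm:displacement}. Randomness enters only in its last paragraph: until then we study actions of the free group $F$.

\subsection{Chains and blocks}

We begin with a standard local-to-global estimate.

\begin{lemma}[chains make progress]
\label{lem:chain}
Let $t\ge 0$ and $\eta>0$. In a $\delta$-hyperbolic space, consider points $x_0,\dots,x_j$ such that $\dist(x_{i-1},x_i)\ge 2t+2\delta+\eta$ for $1\le i\le j$ and $(x_{i-1}\mid x_{i+1})_{x_i}\le t$ for $1\le i<j$. Then $\dist(x_0,x_j)\ge j\eta$.
\end{lemma}

\begin{proof}
We show by induction that $(x_0\mid x_{i+1})_{x_i}\le t+\delta$ for $0\le i<j$. This is clear for $i=0$. If it holds for $i-1$, then
\[
(x_0\mid x_{i-1})_{x_i}=\dist(x_{i-1},x_i)-(x_0\mid x_i)_{x_{i-1}}>t+\delta.
\]
By hyperbolicity $\min\{(x_{i-1}\mid x_0)_{x_i},(x_0\mid x_{i+1})_{x_i}\}\le t+\delta$, so the claim holds for $i$. Hence
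\[
\dist(x_0,x_{i+1})=\dist(x_0,x_i)+\dist(x_i,x_{i+1})-2(x_0\mid x_{i+1})_{x_i}\ge\dist(x_0,x_i)+\eta. \qedhere
\]
\end{proof}

\begin{definition}[blocks and their progress]
A \emph{block} of length $k\ge1$ is a non-empty set $A$ of cyclically reduced words of length $k$, all having the same first letter and the same last letter. It is \emph{$\varepsilon$-large} when $\Card(A)\ge q^{(1-\varepsilon)k}$. Given an isometric action of $F$ on a metric space, the \emph{progress} of $A$ at a point $o$ is
\[
\Prog(A,o)=\min_{u\in A}\dist(o,uo)-2\max_{u,v\in A}(u^{-1}o\mid vo)_o.
\]
\end{definition}

Every concatenation of words from a block is cyclically reduced. Note also that there are countably many blocks, and that the progress of each one depends continuously on finitely many distances.

\subsection{Large blocks for actions on real trees}

We recall some facts about real trees from \cite[\S\S1--2]{CM87}. An isometry $g$ has translation length $\tau(g)=\lim\frac1n\dist(o,g^no)$, and is \emph{hyperbolic} when $\tau(g)>0$. In that case it translates along an axis, the two ends of this axis are its only periodic ends, and
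\begin{equation}
\label{eq:axis}
\dist(o,go)=\tau(g)+2(g^{-1}o\mid go)_o .
\end{equation}
A finitely generated group acting without global fixed point contains a hyperbolic element. Moreover, either it has a subgroup of index at most $2$ fixing an end, on which $\tau$ is the absolute value of a homomorphism to $\R$; or it contains two hyperbolic elements whose axes have no common end.

The next lemma is the analogue for trees of a lemma of Abels, Margulis and Soifer \cite{AMS95}.

\begin{lemma}[bounded corrections]
\label{lem:correction}
Let $F$ act on a real tree without global fixed point. There is a finite set $E\subset F$ such that for every $u\in F$, some $v\in E$ satisfies $\tau(uv)\ge4$.
\end{lemma}

\begin{proof}
Suppose first that $\tau=\lvert\chi\rvert$ on a subgroup $F_0$ of index at most $2$, where $\chi\colon F_0\to\R$ is a homomorphism. The square of a hyperbolic element lies in $F_0$, so we may choose $g\in F_0$ with $\chi(g)\ge8$. Write $F=F_0\cup F_0h^{-1}$. One element $u'$ of $\{u,uh\}$ lies in $F_0$, and one of $u',u'g$ has translation length at least $4$. Thus $E=\{1,g,h,hg\}$ works.

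Suppose now that $g,h$ are hyperbolic and that their axes have no common end. The elements $h^igh^{-i}$ for $i\in\{1,2,3\}$ have distinct attracting ends and distinct repelling ends. Put $v_i=h^ig^nh^{-i}$ and fix a point $o$. There is $R$, independent of $n\ge1$, such that $(v_io\mid v_jo)_o\le R$ and $(v_i^{-1}o\mid v_j^{-1}o)_o\le R$ for $i\ne j$. Choose $n$ so that $\dist(o,v_io)\ge4R+4$ for all $i$.

By the triangle inequality, one element $u'$ of $\{u,uv_1\}$ satisfies $\dist(o,u'o)\ge2R+2$. By $0$-hyperbolicity, at most one index satisfies $(u'^{-1}o\mid v_io)_o>R$, and at most one satisfies $(v_i^{-1}o\mid u'o)_o>R$. For a remaining index $i$, apply Lemma~\ref{lem:chain} with $(\delta,t,\eta)=(0,R,2)$ to the points $o,\ u'o,\ u'v_io,\ u'v_iu'o,\dots$ This gives $\tau(u'v_i)\ge4$. Thus the six elements $v_i$ and $v_1v_i$ form a suitable set $E$.
\end{proof}

\begin{proposition}[trees have large blocks with progress]
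\label{prop:tree}
Let $F$ act on a real tree $T$ without global fixed point. For every $o\in T$ and $\varepsilon\in(0,1)$, there is an $\varepsilon$-large block $A$ with $\Prog(A,o)\ge2$.
\end{proposition}

\begin{proof}
Let $W_j$ be the set of cyclically reduced words of length $j$ with translation length at least $4$. The ball of radius $k$ in $F$ has between $q^k$ and $2q^k$ elements. By Lemma~\ref{lem:correction}, there is $c>0$ such that for large $k$ it contains at least $cq^k$ elements with $\tau\ge4$. Each of them has the reduced form $zwz^{-1}$ with $w\in W_j$ and $\lvert z\rvert\le(k-j)/2$ for some $j\le k$. Hence
\[
cq^k\le\sum_{j=1}^k2q^{(k-j)/2}\Card(W_j).
\]
If we had $\Card(W_j)=O(q^{(1-\varepsilon/2)j})$, the sum would be $O(kq^{(1-\varepsilon/2)k})$, which is absurd. So $\Card(W_j)\ge q^{(1-\varepsilon/2)j}$ for infinitely many $j$.

For such a $j$, sort the words $w\in W_j$ by their first letter, their last letter and the integer part $t$ of $(w^{-1}o\mid wo)_o$. There are $O(j)$ classes, and we let $W$ be the largest one. By \eqref{eq:axis}, every $w\in W$ satisfies $\dist(o,w^{\pm1}o)\ge2t+4$. Let $p^\pm(w)$ be the point of $[o,w^{\pm1}o]$ at distance $t+1$ from $o$. By the definition of $t$ we have $p^+(w)\ne p^-(w)$.

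Colour these finitely many points red or blue, uniformly and independently. For some colouring, the set $A$ of those $w\in W$ with $p^+(w)$ red and $p^-(w)$ blue contains at least a quarter of $W$. For $u,v\in A$ we have $p^-(u)\ne p^+(v)$, so $(u^{-1}o\mid vo)_o<t+1$. Therefore $\Prog(A,o)\ge2$, and $A$ is $\varepsilon$-large if $j$ is large enough.
\end{proof}

\subsection{Degenerations to trees and bounded displacement}

\begin{proposition}[finitely many blocks suffice]
\label{prop:compactness}
Let $\varepsilon\in(0,1)$. There are an integer $n\ge 4$ and $\varepsilon$-large blocks $A_1,\dots,A_n$ with the following property. If an action $\rho$ of $F$ on a geodesic $1$-hyperbolic space has $\Delta:=\Delta(\rho(S))\ge n$, then there are a point $o$ and an index $i\le n$ such that
\[
\Delta_o(\rho(S))\le2\Delta
\qquad\text{and}\qquad
\Prog(A_i,o)\ge\Delta .
\]
\end{proposition}

\begin{proof}
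Enumerate all $\varepsilon$-large blocks as $A_1,A_2,\dots$ and suppose that for every $n\ge4$ the property fails for some action $\rho_n$ on a space $(X_n,\dist_n)$. Put $\Delta_n=\Delta(\rho_n(S))\ge n$, and choose $o_n\in X_n$ with $\Delta_{o_n}(\rho_n(S))\le2\Delta_n$. Then $\Prog(A_i,o_n)<\Delta_n$ for all $i\le n$.

Let $(T,o)$ be the limit of the pointed spaces $(X_n,\dist_n/\Delta_n,o_n)$ along a non-principal ultrafilter (see \cite[Chapter I.5]{BH99}). It is geodesic and $0$-hyperbolic, hence a real tree. Each letter moves $o_n$ by at most $2$ for the rescaled distance, so $F$ acts on $T$. Every point of $X_n$ is moved by at least $1$ by some letter. As $S$ is finite, the same is true in $T$, so there is no global fixed point. Finally, passing to the limit gives $\Prog(A_i,o)\le1$ for all $i$. This contradicts Proposition~\ref{prop:tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:displacement}]
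After rescaling we may assume $\delta=1$. Apply Proposition~\ref{prop:compactness} with $\varepsilon=d/2$, and set $C=n$.

Let $A$ be one of $A_1,\dots,A_n$, with length $k$, first letter $a$ and last letter $b$. Choose a letter $x\notin\{a^{-1},b^{-1}\}$, put $j=\lfloor\ell/k\rfloor$ and define
\[
\mathcal{L}_\ell(A)=\{u_1\cdots u_j\,x^{\ell-jk}\colon u_1,\dots,u_j\in A\}.
\]
These words are cyclically reduced of length $\ell$, and there are at least $q^{(1-\varepsilon)(\ell-k)}$ of them.

Consider an action $\rho$ of $F$ with $\Delta=\Delta(\rho(S))\ge n$, and let $o$ and $A=A_i$ be given by the proposition. Lemma~\ref{lem:chain} applies to the points $o,\ u_1o,\ u_1u_2o,\dots$ with $\eta=\Delta-2\ge\Delta/2$. Hence every $w\in\mathcal{L}_\ell(A)$ satisfies
\[
\dist(o,wo)\ge j\Delta/2-2k\Delta .
\]
This is positive as soon as $j>4k$, a condition on $\ell$ which does not involve $\rho$. Thus for large $\ell$, if each of the $n$ sets $\mathcal{L}_\ell(A_i)$ contains a relator, then no such action factors through $\Gamma$.

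Since $\Card(\Omega_\ell)\le2q^\ell$, a random relator lies in $\mathcal{L}_\ell(A)$ with probability at least $\frac12q^{-\varepsilon\ell-k}$. The probability that none does is at most $\exp(-\frac12q^{d\ell/2-k})$, which tends to $0$.
\end{proof}

\section{Displacement and degree in the Cremona group}
\label{sec:cremona}

In this section $\K$ is algebraically closed, of any characteristic, and we prove Theorem~\ref{thm:degree}.

\subsection{The Picard--Manin space}
\label{subsec:picard-manin}

We refer to \cite{Man86, Can11, BC16} for the following construction. A \emph{model} is a smooth projective surface with a birational map to $\Proj^2$. Let $\ZZ$ be the direct limit of the groups $\Pic(X)$ over all models $X$, under pull-back by birational morphisms. The intersection form on $\ZZ\otimes\R$ has signature $(1,\infty)$. We call the elements of $\ZZ$ \emph{integral} classes.

For a model $X$, let $\BB(X)$ be the set of its points, proper or infinitely near, and let $e_p$ be the class of the total exceptional divisor of $p\in\BB(X)$. Every class has a unique finite expansion
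\[
c=c_X-\sum_{p\in\BB(X)}m_pe_p,\qquad c_X\in\Pic(X)\otimes\R,
\]
where the $e_p$ have square $-1$ and are orthogonal to one another and to $\Pic(X)$. If $c$ is nef, then its \emph{multiplicities} $m_p$ are non-negative, and $m_{p'}\le m_p$ whenever $p'$ is infinitely near to $p$.

The number $\omega(c)=-K_Y\cdot c$ does not depend on the model $Y$ on which $c$ is defined, and we have
\begin{equation}
\label{eq:noether}
c^2=c_X^2-\sum_p m_p^2,
\qquad
\omega(c)=-K_X\cdot c_X-\sum_p m_p .
\end{equation}
The group $\Cr_2(\K)$ acts on $\ZZ$ preserving the intersection form, the linear form $\omega$ and the nef classes. The class $L$ of a line satisfies $L^2=1$ and $\omega(L)=3$, and $\deg(g)=L\cdot gL$.

\begin{definition}[hyperbolic space and convex hull]
Let $\Hyp=\{c\in\ZZ\otimes\R\colon c^2=1,\ c\cdot L>0\}$, with the distance given by $\cosh\dist(c,c')=c\cdot c'$. Let $\EE\subset\Hyp$ consist of the classes which are non-negative linear combinations of the $gL$ for $g\in\Cr_2(\K)$.
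\end{definition}

The set $\EE$ is convex and invariant, and its elements are nef with $\omega>0$. It is a geodesic $\operatorname{CAT}(-1)$ space, hence $\log(2)$-hyperbolic by \cite{NS16}, and in particular $1$-hyperbolic.

\begin{lemma}[short isotropic classes are fixed]
\label{lem:lorentz}
Let $c\in\Hyp$ and $s\in\Cr_2(\K)$ satisfy $\dist(c,sc)\le\Delta$. For every class $u$ with $u^2\ge0$ and $u\cdot c>0$, we have
\[
0\le u\cdot su\le2e^{\Delta}(u\cdot c)^2 .
\]
If moreover $u$ is integral and $2e^\Delta(u\cdot c)^2<1$, then $su=u$.
\end{lemma}

\begin{proof}
The opposite of the intersection form is a scalar product $\langle\, ,\rangle$ on $c^\perp$. Write $u=(u\cdot c)(c+u')$ with $u'\in c^\perp$, so that $\lVert u'\rVert\le1$. For two such classes we have
\[
u\cdot v=(u\cdot c)(v\cdot c)(1-\langle u',v'\rangle).
\]
This lies between $0$ and $2(u\cdot c)(v\cdot c)$, and vanishes only if $u$ and $v$ are proportional. Writing $s^{-1}c=\cosh(t)c+\sinh(t)e$ with $0\le t\le\Delta$ and $e$ a unit vector of $c^\perp$, we find $0<su\cdot c=u\cdot s^{-1}c\le e^\Delta(u\cdot c)$. The inequalities follow by taking $v=su$.

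Under the additional assumptions, the integer $u\cdot su$ vanishes, so $su$ is a positive multiple of $u$. An automorphism of a free abelian group preserves divisibility, hence $su=u$.
\end{proof}

\subsection{Reduction on Hirzebruch surfaces}

A \emph{ruled model} is a model $X$ isomorphic to a Hirzebruch surface $\Hirz_n$, together with a ruling $X\to\Proj^1$. We denote by $f$ the class of a fibre and by $E$ a section with $E^2=-n$. Recall that
\[
f^2=0,\quad E\cdot f=1,\quad -K_X\cdot f=2,\quad -K_X\cdot E=2-n,\quad K_X^2=8 .
\]
Given $c\in\EE$, we put $a=c\cdot f>0$ and define $b\in\R$ by $c_X=-\frac a2K_X+bf$. Then \eqref{eq:noether} reads
\begin{equation}
\label{eq:ab}
1=2a^2+2ab-\sum_p m_p^2,
\qquad
\omega(c)+\sum_p m_p=4a+2b,
\end{equation}
and since $c$ is nef we have
\begin{equation}
\label{eq:section}
c\cdot E=\tfrac a2(2-n)+b\ge0 .
\end{equation}

\begin{proposition}[reduced ruled model]
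\label{prop:reduction}
Let $c\in\EE$ be a positive multiple of an integral class. There is a ruled model on which, setting $\mu=\frac a2+\min\{b,0\}$, all multiplicities satisfy $0\le m_p\le\mu$ and
\begin{equation}
\label{eq:key}
a\lvert b\rvert+\mu\,\omega(c)+\sum_p m_p(\mu-m_p)\le1 .
\end{equation}
\end{proposition}

\begin{proof}
As $X$ ranges over the ruled models, the positive numbers $a$ and $c_X^2$ take their values in discrete subgroups of $\R$. Choose $X$ so that $a$ is minimal, and then so that $c_X^2$ is minimal. It suffices to bound $m_p$ at the proper points $p\in X$.

The elementary transformation at $p$ blows up $p$ and contracts the strict transform of its fibre, which has class $f-e_p$. It yields a ruled model $X'$ with the same class $f$, and with $c_{X'}^2=c_X^2-m_p^2+(a-m_p)^2$. By minimality $m_p\le a/2$. This is the desired bound when $b\ge0$.

Suppose that $b<0$, so that $n\le1$ by \eqref{eq:section}. If $n=0$, then $E$ is a fibre of the other ruling and $c\cdot E=a+b<a$, contradicting minimality. Thus $n=1$ and $c\cdot E=\mu\ge 0$. If $p\in E$, then $E-e_p$ is effective, so $m_p\le\mu$. If $p\notin E$, contract $E$ and blow up $p$. We obtain a ruled model with fibre class $E+f-e_p$, so by minimality $\mu+a-m_p\ge a$, and again $m_p\le\mu$.

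Finally, the two relations \eqref{eq:ab} combine into
\[
1=\bigl(2a^2+2ab-\mu(4a+2b)\bigr)+\mu\,\omega(c)+\sum_p m_p(\mu-m_p).
\]
When $b\ge0$, the first term equals $ab$. When $b<0$, it equals $\lvert b\rvert(3a+2b)$, which is at least $a\lvert b\rvert$ because $a+2b=2\mu\ge0$.
\end{proof}

\subsection{Two cusps and a thick part}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The multiples of integral classes are dense in $\EE$, so we may choose such a class $c$ with $\Delta_c(\Sigma)<\Delta$. Let $X$ be the ruled model of Proposition~\ref{prop:reduction}. All terms in \eqref{eq:key} are non-negative, so $\lvert b\rvert\le1/a$. We distinguish three cases according to the size of $a$.

\medskip
\emph{\underline{Case 1:} Suppose that $2e^\Delta a^2<1$.}

By Lemma~\ref{lem:lorentz}, the group $G$ fixes $f$. It therefore preserves the pencil $\lvert f\rvert$ of fibres of $X\to\Proj^1$, and the first conclusion holds.

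\medskip
\emph{\underline{Case 2:} Suppose that $a>9e^{\Delta/2}$.}

We have $\mu\ge a/2-1/a\ge a/3$. Let $P=\{p\in\BB(X)\colon m_p>\mu/2\}$. Inequality \eqref{eq:key} gives
\begin{equation}
\label{eq:cusp}
\omega(c)+\sum_{p\notin P}m_p+\sum_{p\in P}(\mu-m_p)\le\frac2\mu\le\frac6a .
\end{equation}
With the second relation in \eqref{eq:ab}, this shows that $\lvert\mu\Card(P)-(4a+2b)\rvert\le6/a$. On the other hand $\lvert4a+2b-8\mu\rvert\le6\lvert b\rvert\le6/a$. Hence $\lvert\Card(P)-8\rvert\le36/a^2<1$, so that $\Card(P)=8$.

If a point of $P$ is infinitely near to $p$, then $p\in P$. We may thus blow up $P$ to obtain a model $Y$. The integral class $h=-K_Y$ has $h^2=0$, and by \eqref{eq:noether} every class $u$ satisfies
\begin{equation}
\label{eq:form}
h\cdot u-\omega(u)=\sum_{p\in\BB(Y)}m_p(u).
\end{equation}
Taking $u=c$ and using \eqref{eq:cusp}, we find $0<h\cdot c\le6/a$. Therefore $2e^\Delta(h\cdot c)^2<72/81$, and $G$ fixes $h$ by Lemma~\ref{lem:lorentz}.

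The linear form \eqref{eq:form} is thus $G$-invariant. Let $g\in G$ and let $u$ be a very ample class on $Y$. The form vanishes at $u$, hence at $g^{-1}u$. The multiplicities of the nef class $g^{-1}u$ are non-negative with zero sum, so they all vanish. This means that the transform of the linear system $\lvert u\rvert$ has no base point on $Y$, that is, $g$ is a morphism $Y\to Y$. The same holds for $g^{-1}$, so $G\subset\Aut(Y)$ and the second conclusion holds.

\medskip
\emph{\underline{Case 3:} Suppose that $a\le9e^{\Delta/2}$ and $1/a\le\sqrt2\,e^{\Delta/2}$.}

In toric coordinates $(x,y)$ on $\Hirz_n$, the sections of $H=E+(n+1)f$ are spanned by $1,x,\dots,x^{n+1},y,xy$. The net spanned by $1,x,y$ defines a birational map $X\dashrightarrow\Proj^2$. It pulls back the class of a line to a class $L'=\varphi L$ with $\varphi\in\Cr_2(\K)$, and $H-L'$ is effective on a suitable model. Since $c$ is nef, and since $na/2\le a+b$ by \eqref{eq:section}, we get
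\[
c\cdot L'\le c\cdot H=b+2a+\tfrac{na}2\le3a+2b\le(27+2\sqrt2)\,e^{\Delta/2}\le30\,e^{\Delta/2}.
\]
By Lemma~\ref{lem:lorentz}, every $s\in\Sigma$ satisfies $\deg(\varphi^{-1}s\varphi)=L'\cdot sL'\le1800\,e^{2\Delta}$.
\end{proof}

\begin{remark}[cusps cannot be ignored]
An involution has minimal displacement $0$, but the Jonqui\`eres involutions fix curves of unbounded genus, so their degrees cannot be bounded up to conjugacy. In Case 2 we do not claim that $Y$ carries a genus one fibration: we will only use that $\Pic(Y)$ has rank $10$ and contains $f$.
\end{remark}

\section{Birational actions of bounded degree}
\label{sec:bounded}

In this section we prove Theorem~\ref{thm:bounded}. We show that there are few possible kernels, and that each of them misses a definite proportion of $\Omega_\ell$.

\subsection{Zero-patterns over all fields}

Denote by $\lVert\Phi\rVert$ the sum of the absolute values of the coefficients of an integer polynomial $\Phi$. This norm is submultiplicative.

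\begin{lemma}[counting zero-patterns]
\label{lem:patterns}
Let $B\ge1$, and let $\Phi_1,\dots,\Phi_N$ be integer polynomials in $v$ variables with $\deg\Phi_i\le B$ and $\lVert\Phi_i\rVert\le2^B$. As $\K$ ranges over all fields and $\xi$ over $\K^v$, the number of distinct sets $I(\xi)=\{i\colon\Phi_i(\xi)\ne0\}$ is at most $2(NB+1)^{v+1}$.
\end{lemma}

\begin{proof}
Let $I(\xi_1),\dots,I(\xi_Z)$ be the distinct sets, and put $\Psi_j=\prod_{i\in I(\xi_j)}\Phi_i$. Then $\Psi_j(\xi_k)\ne0$ if and only if $I(\xi_j)\subset I(\xi_k)$.

Consider a combination $\sum_j\epsilon_j\Psi_j$ with $\epsilon_j\in\{-1,0,1\}$ not all zero. Among the indices with $\epsilon_k\ne0$, choose one for which $I(\xi_k)$ is minimal. At $\xi_k$ the combination takes the value $\pm\Psi_k(\xi_k)\ne0$, so it is a non-zero integer polynomial. Hence the $2^Z$ subset sums of the $\Psi_j$ are distinct.

These sums have degree at most $NB$, so they involve at most $(NB+1)^v$ monomials. Since $Z\le2^N$, their coefficients have absolute value at most $2^{2NB}$, and thus take at most $2^{2NB+2}$ values. Therefore $Z\le(2NB+2)(NB+1)^v$.
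\end{proof}

\begin{proposition}[few kernels]
\label{prop:kernels}
Given $r,m,D$, there is a constant $C'$ with the following property. As $\K$ ranges over all fields, and $\rho\colon F\to\Bir(\Proj^m_\K)$ over all homomorphisms with $\deg\rho(s)\le D$ for $s\in S$, the number of distinct sets $\Omega_\ell\cap\ker\rho$ is at most $e^{C'\ell}$ for all $\ell\ge1$.
\end{proposition}

\begin{proof}
For each letter $s$, let $T_s$ be an $(m+1)$-tuple of forms of degree $D$ in $x=(x_0,\dots,x_m)$, whose coefficients are independent indeterminates, denoted collectively by $t$. Define tuples of polynomials in $\Z[t,x]$ by $P_\emptyset=x$ and $P_{sw}=T_s(P_w)$. Let $M$ be the number of monomials of degree $D$ in $x$. By induction, for a word $w$ of length $\ell$, the entries of $P_w$ have total degree at most $(D+1)^\ell$ and norm at most $M^{(D+1)^\ell}$. With new indeterminates $y_1,\dots,y_m$, put
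\[
\Phi_w=\sum_{i=1}^my_i\,(x_iP_{w,0}-x_0P_{w,i})\in\Z[t,x,y].
\]

Given $\rho$, represent each $\rho(s)$ by forms of degree exactly $D$, multiplying by a power of $x_0$ if necessary. This specializes $t$ to a tuple $t_\rho$ of elements of $\K$. The maps are dominant, so by induction $P_w(t_\rho,x)$ is non-zero and represents $\rho(w)$. Hence $\rho(w)=1$ if and only if $\Phi_w$ vanishes at the point $(t_\rho,x,y)$, whose coordinates lie in the field $\K(x,y)$.

We conclude by Lemma~\ref{lem:patterns}, since $v$ is fixed while $N=\Card(\Omega_\ell)$ and $B$ grow at most exponentially in $\ell$.
\end{proof}

\subsection{Escaping from the kernels}

\begin{lemma}[kernels miss many words]
\label{lem:escape}
Let $\ell\ge6$, and let $\rho$ be a homomorphism defined on $F$ which is non-trivial on $F^+$. The proportion of words of $\Omega_\ell$ lying outside $\ker\rho$ is at least $q^{-5}$.
\end{lemma}

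\begin{proof}
The group $F^+$ is generated by the elements $s's^{-1}$ for $s,s'\in S$, so there are letters with $\rho(s)\ne\rho(s')$. Choose a letter $x\notin\{s^{-1},s'^{-1}\}$. For every reduced word $u$ of length $\ell-5$, there are letters $y,z$ such that both $yxsxzu$ and $yxs'xzu$ are cyclically reduced, because each of $y,z$ has to avoid only two letters. These two words have different images, so one of them lies outside $\ker\rho$. There are $2rq^{\ell-6}$ choices for $u$, and $\Card(\Omega_\ell)\le2rq^{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
If the conclusion fails, then all relators lie in one of the sets $\Omega_\ell\cap\ker\rho$ of Proposition~\ref{prop:kernels}, with $\rho$ non-trivial on $F^+$. By Lemma~\ref{lem:escape}, this has probability at most $\exp(C'\ell-q^{d\ell-5})$, which tends to $0$.
\end{proof}

We will use the linear case, due to \cite{KL19}, in the following form.

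\begin{corollary}[linear and solvable quotients]
\label{cor:linear}
Fix $m\ge1$. A.a.s., every linear representation of $\Gamma^+$ of dimension at most $m$ over any field is trivial. In particular $\Gamma^+$ has no non-trivial solvable quotient.
\end{corollary}

\begin{proof}
The induced representation of $\Gamma$ takes values in $\GL_{2m}(\K)$, which is a group of birational maps of $\Proj^{2m}_\K$ of degree $1$. By Theorem~\ref{thm:bounded} its restriction to $\Gamma^+$ is trivial, and this restriction contains the original representation. For the last claim, a non-trivial finitely generated solvable group has a non-trivial homomorphism to $\C^*$.
\end{proof}

\section{Birational actions of random groups on surfaces}

\subsection{The case of the plane}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be the constant of Theorem~\ref{thm:displacement}, and put $\Delta=C+1$ and $D=\lceil1800\,e^{2\Delta}\rceil$. A.a.s., the group $\Gamma$ satisfies the conclusions of Theorem~\ref{thm:displacement}, of Theorem~\ref{thm:bounded} for the pair $(2,D)$, and of Corollary~\ref{cor:linear} for $m=10$. None of these conditions refers to a particular field. Fix such a group.

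Let $\rho\colon\Gamma\to\Cr_2(\K)$ be a homomorphism. We may assume that $\K$ is algebraically closed. The space $\EE$ is geodesic and $1$-hyperbolic, so $\Delta(\rho(S))<\Delta$, and Theorem~\ref{thm:degree} applies to $\Sigma=\rho(S)$.

In its first case, $\Gamma^+$ acts trivially on the base of the pencil, since $\PGL_2(\K)$ embeds in $\GL_4(\K)$. Thus $\rho(\Gamma^+)$ lies in $\PGL_2(\K(x))\subset\GL_4(\K(x))$, and it is trivial.

In its second case, $\Gamma^+$ acts trivially on $\Pic(Y)\simeq\Z^{10}$. It therefore fixes the fibre class of the Hirzebruch surface and preserves the corresponding pencil. We conclude as in the first case.

In its third case, a conjugate of $\rho$ sends all letters to maps of degree at most $D$, so it is trivial on $\Gamma^+$.
\end{proof}

\subsection{The case of other complex surfaces}

We use the Enriques--Kodaira classification, for which we refer to \cite{BHPV04}. Recall that a minimal surface $X$ of non-negative Kodaira dimension has $\Bir(X)=\Aut(X)$, that this group is finite when $X$ is of general type, and that it acts faithfully on $H^2(X,\Z)\simeq\Z^{22}$ when $X$ is a K3 surface.

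\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
Assume the conclusions of Theorem~\ref{thm:main} and of Corollary~\ref{cor:linear} for $m=22^2$. Suppose that $X$ is minimal, is not of general type, and is not ruled or elliptic over a curve of genus at least $2$. We show that $\Gamma^+$ acts trivially.
\begin{itemize}
\item If $X$ is rational, this is Theorem~\ref{thm:main}.

\item If $X$ is irrational ruled, bielliptic, or of Kodaira dimension $1$, then its Albanese or Iitaka fibration $X\to B$ is invariant under $\Bir(X)$, and $B$ has genus at most $1$. The group $\Aut(B)$ is solvable or equal to $\PGL_2(\C)$, so $\Gamma^+$ acts trivially on $B$. It then acts on the generic fibre, a curve of genus at most $1$ over $\C(B)$, and it does so trivially for the same reason.

\item If $X$ is abelian, then $\Aut(X)$ is an extension of a subgroup of $\GL_2(\C)$ by the abelian group of translations, and Corollary~\ref{cor:linear} applies to both.

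\item If $X$ is a K3 surface, then $\Aut(X)\subset\GL_{22}(\Z)$.

\item If $X$ is an Enriques surface, then $\Aut(X)$ is the centralizer of the covering involution $\iota$ of its K3 cover, divided by $\langle\iota\rangle$. Hence it embeds in $\GL(H^+)\times\PGL(H^-)$, where $H^\pm$ are the eigenspaces of $\iota$ on the rational second cohomology of the cover. Both factors are linear in dimension at most $22^2$.
\end{itemize}

Conversely, let $d<1/6$. A.a.s., the group $\Gamma$ is infinite and hyperbolic \cite{Gro93, Oll05}, and acts freely and cocompactly on a $\operatorname{CAT}(0)$ cube complex \cite{OW11}. By \cite{Ago13} it virtually embeds in a right-angled Artin group, so some normal subgroup $\Gamma_0$ of finite index has a non-trivial homomorphism to $\Z$. Inducing it gives a homomorphism $\Gamma\to\Z[Q]\rtimes Q$ with infinite image, where $Q=\Gamma/\Gamma_0$.

Let $B$ be a smooth projective curve on which $Q$ acts faithfully. By the normal basis theorem, the module $\Z[Q]$ embeds in the additive group of $\C(B)$. Finally, $\C(B)\rtimes Q$ acts faithfully and birationally on $B\times\Proj^1$, a function $\psi$ acting by $(x,y)\mapsto(x,y+\psi(x))$.
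\end{proof}

\end{document}
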